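\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Aut{Aut}

\title{Arbitrarily negative curves on blow-ups\\ of the complex plane at eleven points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that smooth irreducible curves on blow-ups of the complex projective plane at eleven distinct points can have arbitrarily negative self-intersection. Hence the Harbourne constant of the plane, which was expected to be $-4$, is $-\infty$, and so is that of every smooth complex projective surface. Negativity of curves and denominators of Zariski decompositions are unbounded in algebraic families of complex surfaces, even of surfaces with ample canonical class. The eleven points vary with the curve, and the Bounded Negativity Conjecture for one fixed surface remains open.
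\end{abstract}

\section{Introduction}

We work over $\C$. For a smooth projective surface $S$, let $b(S)$ be the supremum of $-C^2$ over all reduced irreducible curves $C\subset S$. The Bounded Negativity Conjecture predicts that $b(S)<\infty$; see \cite{Duke}. Bauer, Pokora and Schmitz \cite{BPS} proved that this is equivalent to the finiteness of $d(S)$, the supremum of the denominators in the Zariski decompositions of pseudo-effective integral divisors.

Much of the work on the conjecture looks for bounds that hold uniformly on all blow-ups of a given surface. Following \cite{Lines}, put
\[
H(S;s)=\inf\frac{\widetilde C^{\,2}}{s},\qquad H(S)=\inf_{s\ge1}H(S;s).
\]
The first infimum runs over all sets of $s$ distinct points of $S$ and all reduced curves $C\subset S$, and $\widetilde C$ is the strict transform of $C$ on the blow-up at these points. These are the \emph{$H$-constants}, or Harbourne constants. Finiteness of $H(S;s)$ would give bounded negativity on all these blow-ups at once.

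\subsection*{Previous results}

Bauer, Di Rocco, Harbourne, Huizenga, Lundman, Pokora and Szemberg \cite{Lines} proved that $\widetilde C^{\,2}/s>-4$ when $C$ is a union of lines in $\PP^2$. They expected the same bound for all reduced plane curves \cite[Problem 3.10]{Lines}, and they left open whether $H(S)=-\infty$ for any surface \cite[Example 2.2]{Lines}. Roulleau \cite{Rou} showed that configurations of cubics give ratios tending to $-4$. For irreducible plane curves, the best known ratios tend to $-2$ from above. Harbourne \cite[Open Problems 2.2.6 and 2.2.7]{Har} asked whether $-4$ and $-2$ are the true infima. To our knowledge, no reduced complex plane curve with ratio $\le-4$, and no irreducible one with ratio $\le-2$, was known; see also \cite{DHS,PR}.

Hao \cite{Hao} bounded $C^2$ from below in terms of the surface and the geometric genus of $C$. In positive characteristic, Cheng and van Dobben de Bruyn \cite{CD} used Frobenius to construct rational surfaces without bounded negativity.

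\subsection*{New results}

We show that no uniform bound exists, even when the number of points is fixed.

\begin{theorem}\label{main}
Let $n\ge5$ be an integer prime to $6$. There is a smooth complex projective rational surface $Y_n$ of Picard number $12$ that contains infinitely many smooth irreducible curves $C$ with
\[
C^2=-\frac{n^2+11}{12},\qquad g(C)=\frac{(n-1)(5n-7)}{24}.
\]
If $n\ge37$, then $Y_n$ is the blow-up of $\PP^2$ at eleven distinct points.
\end{theorem}

For example, $n=37$ gives a curve of genus $267$ and self-intersection $-115$. The first corollary answers the questions of \cite{Lines} and \cite{Har} quoted above.

\begin{corollary}\label{corH}
We have $H(\PP^2;s)=-\infty$ for every $s\ge11$, even if only irreducible curves are allowed. For every smooth complex projective surface $S$ we have $H(S;s)=-\infty$ for all large $s$. In particular $H(S)=-\infty$.
\end{corollary}

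The phenomenon also occurs for minimal surfaces of general type.

\begin{corollary}\label{corG}
There is a smooth projective family of surfaces with ample canonical class, over an irreducible complex variety, whose fibres contain smooth irreducible curves of arbitrarily negative self-intersection.
\end{corollary}

So for such surfaces $b(S)$ cannot be bounded in terms of the Chern numbers, the diffeomorphism type, or the degree of a projective embedding. Zariski denominators behave in the same way. In particular, the bound $d(S)\le b(S)^{\rho(S)-1}$ of \cite{BPS} cannot be replaced, on blow-ups of the plane, by any bound depending only on the Picard number $\rho(S)$.

\begin{corollary}\label{corZ}
We have $d(Y_n)\ge(n^2+11)/12$.
\end{corollary}

Theorem~\ref{main} also gives a negative answer to a uniformity question of \cite{CD}; see Remark~\ref{remCD}.

\subsection*{What is not proved}

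The surface $Y_n$ depends on $n$, so Theorem~\ref{main} does not disprove the Bounded Negativity Conjecture. It disproves the version of the conjecture for algebraic families.

The number eleven is within one of optimal. On a blow-up of at most nine distinct points, $-K$ is effective. By adjunction, an irreducible curve with $C^2<-2$ is then a component of an anticanonical divisor. It therefore has degree at most $3$, which gives $C^2\ge-8$. The case of ten points remains open.

\subsection*{The idea}

On an elliptic surface, torsion sections are pairwise disjoint and have negative normal bundle. So the closure of the $n$-torsion of the generic fibre would be very negative, were it not for its singularities on the singular fibres. At a fibre with potentially good reduction, a bounded number of blow-ups removes these singularities. At a nodal fibre, the number of blow-ups needed grows with $n$.

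We start from a rational elliptic surface with exactly one nodal fibre, and we twist it so that this fibre acquires multiplicity $n$. The twisted torsion curve turns out to be smooth along the multiple fibre, with no blow-up at all. Since there is only one multiple fibre, the twisted surface is still rational of Picard number $10$.

The twisting is classical. It is the Ogg--Shafarevich form of Kodaira's logarithmic transformation, and it produces a Halphen surface of index $n$; see \cite[\S2]{CaD} for these surfaces. We carry it out explicitly.

\subsection*{Standard facts used}

We use the following facts from \cite[Chapters III and V]{BHPV} and \cite[Chapters IV and V]{Sil2}.

\begin{itemize}
\item A genus one curve over $\C(t)$ or $\C((u))$ has a unique relatively minimal regular model. Forming this model commutes with completing the base, and automorphisms of the curve extend to it. Its canonical class has degree zero on every component of a fibre.
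\item If $X\to\PP^1$ is a relatively minimal genus one fibration with fibre $f$ and multiple fibres $m_iF_i$, then $12\chi(\mathcal O_X)=e(X)$ and
\[
K_X\sim(\chi(\mathcal O_X)-2)f+\sum(m_i-1)F_i .
\]
\item Let $E$ be an elliptic curve over $L=\C((u))$ with multiplicative reduction and minimal discriminant of valuation $m$. Its special fibre has type $I_m$, and there is a Galois equivariant isomorphism $E(\overline L)\cong\overline L^{\,*}/q^{\Z}$, where $q\in L$ has valuation $m$ (Tate).
\item The smooth locus of the minimal regular model of an elliptic curve is its N\'eron model.
\end{itemize}

\section{An elliptic curve and its torsion}\label{secE}

Fix $n\ge5$ prime to $6$. Let $k=\C(t)$, and let $k_b$ be its completion at $b\in\PP^1$. Consider the elliptic curve
\[
E:\quad y^2=x^3-3t(t-1)^3x+2t^2(t-1)^4
\]
over $k$, and put $V=E[n](\overline k)\cong(\Z/n)^2$. Up to a nonzero constant, the discriminant is
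\[
-t^3(t-1)^9+t^4(t-1)^8=t^3(t-1)^8 .
\]
So $E$ has good reduction outside $\{0,1,\infty\}$. With $u=1/t$, the equation at infinity is
\[
y^2=x^3-3(1-u)^3x+2(1-u)^4 ,
\]
whose discriminant is a constant times $u(1-u)^8$. So the reduction at $\infty$ has type $I_1$.

\begin{lemma}\label{additive}
Let $b\in\{0,1\}$, and let $\gamma$ be a topological generator of $\Gal(\overline k_b/k_b)$.
\begin{enumerate}
\item[(a)] For $b=0$ we have $\gamma^2=-1$ on $V$. The minimal regular model has a fibre of type $III$, that is, two $(-2)$-curves tangent at a point. Blow up this point, and then the point given by the common tangent direction. Let $G'$ and $G$ be the first and second exceptional curves on the resulting model, so that its special fibre is
\[
4G+2G'+A+B .
\]
The closure of $E[n]$ in this model is a disjoint union of regular branches. One branch is a section, which meets $A$, say. The other $(n^2-1)/4$ branches have degree $4$ over the base, and they meet only $G$, transversally.
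\item[(b)] For $b=1$ we have $\gamma^2+\gamma+1=0$ on $V$. The minimal regular model has a fibre of type $IV^*$. The closure of $E[n]$ in it is the disjoint union of one section and $(n^2-1)/3$ regular branches of degree $3$ over the base.
\end{enumerate}
\end{lemma}

\begin{proof}
For $b=0$ put $d=4$ and substitute $t=s^4$, $x=s^2\xi$, $y=s^3\eta$. This gives
\[
\eta^2=\xi^3-3(t-1)^3\xi+2s^2(t-1)^4 ,
\]
with an action of $\mu_4$ generated by $(s,\xi,\eta)\mapsto(is,-\xi,i\eta)$. For $b=1$ put $d=3$ and substitute $t-1=s^3$, $x=s^4\xi$, $y=s^6\eta$. This gives
\[
\eta^2=\xi^3-3ts\,\xi+2t^2 ,
\]
with an action of $\mu_3$ generated by $(s,\xi,\eta)\mapsto(\omega s,\omega^{-1}\xi,\eta)$, where $\omega=e^{2\pi i/3}$.

In each case the equation defines a smooth elliptic curve $\mathcal E$ over $\C[[s]]$. The special fibre $\mathcal E_0$ is $\eta^2=\xi^3+3\xi$, respectively $\eta^2=\xi^3+2$. The $n$-torsion of $\mathcal E$ consists of $n^2$ disjoint sections. Reduction identifies $V$ with $\mathcal E_0[n]$, and $\gamma$ acts through an automorphism of $\mathcal E_0$ of order $d$. This gives the relations for $\gamma$.

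The quotient $Q=\mathcal E/\mu_d$ is a normal model of $E_{k_b}$. Its special fibre is the curve $\mathcal E_0/\mu_d\cong\PP^1$ with multiplicity $d$. Let $\widetilde Q$ be the minimal resolution of $Q$, and call the strict transform of this curve the central component.

Let $d=4$. The origin and $(0,0)$ are fixed by $\mu_4$. In the local coordinates $(s,\xi/\eta)$ and $(s,\eta)$ at these points, the generator acts by $(i,i)$. The other two points of order $2$ form one orbit with stabilizer $\mu_2$, and all other orbits are free. So $Q$ has two singular points of type $\frac14(1,1)$ and one of type $A_1$. They are resolved by two $(-4)$-curves $A,B$ and a $(-2)$-curve $G'$, each meeting the central component $G$ transversally once. The fibre has degree zero on each of its components. Hence it equals $4G+2G'+A+B$, and $G^2=-1$. Contracting $G$ and then $G'$ leaves two tangent $(-2)$-curves. Thus $\widetilde Q$ is the model described in (a).

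Let $d=3$. The fixed points are the origin and $(0,\pm\sqrt2)$, and they are $3$-torsion points. The generator acts by $(\omega,\omega^{-1})$ at each of them, so $Q$ has three singular points of type $A_2$. The fibre of $\widetilde Q$ consists of the central component, of multiplicity $3$, and three chains of $(-2)$-curves with multiplicities $2,1$. The central component has self-intersection $-2$. So $\widetilde Q$ is minimal, of type $IV^*$.

Since $n$ is prime to $6$, in both cases $\mu_d$ acts freely on $\mathcal E_0[n]\setminus\{0\}$. So $\mathcal E\to Q$ is \'etale along the nonzero $n$-torsion sections. Their images are $(n^2-1)/d$ disjoint regular branches of degree $d$, which avoid the singular points of $Q$ and meet the central component transversally. The closure of the origin in $\widetilde Q$ is a section, so it meets only a component of multiplicity one. Its closed point lies over a singular point of $Q$, so it is disjoint from the other branches.
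\end{proof}

\begin{lemma}\label{point}
The point $P=(0,\sqrt2\,t(t-1)^2)\in E(k)$ has infinite order.
\end{lemma}

\begin{proof}
In the smooth model $\mathcal E$ for $b=0$, the point $P$ reduces to $(0,0)$, which has order $2$. In the model for $b=1$ it reduces to $(0,\sqrt2)$, which has order $3$. In residue characteristic zero, reduction preserves the order of a torsion point. So $P$ is not torsion.
\end{proof}

\section{The twist}

Let $\Gamma$ be the Galois group of the maximal extension of $k$ unramified outside $\{0,1,\infty\}$. It is the profinite completion of $\pi_1(\PP^1\setminus\{0,1,\infty\})$. So, for suitable embeddings of $\overline k$ in $\overline k_0$ and $\overline k_\infty$, it is freely generated by the images $\gamma_0$ and $\gamma_\infty$ of topological generators of the two local Galois groups. We use the same symbols for these generators. The Galois action on $V$ factors through $\Gamma$.

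Write $E(\overline k_\infty)=\overline k_\infty^{\,*}/q^{\Z}$, where $q$ has valuation $1$. The valuation induces a Galois invariant homomorphism
\[
\nu:E(\overline k_\infty)\longrightarrow\Q/\Z .
\]
Let $w\in V$ be the class of an $n$-th root of $q$. Then $\nu(w)=1/n$, and $z=\gamma_\infty w-w$ is the class of a primitive $n$-th root of unity. Thus $w,z$ is a basis of $V$, and $\gamma_\infty z=z$.

Since $\Gamma$ is free, we can define a continuous homomorphism $\Gamma\to V\rtimes\Aut(V)$, that is, an affine action $*$ on $V$, by
\begin{equation}\label{action}
\gamma_0*v=\gamma_0v,\qquad \gamma_\infty*v=\gamma_\infty v+w .
\end{equation}
It has the form $\gamma*v=\gamma v+c(\gamma)$ for a continuous cocycle $c$ with values in $V$. Regard $c$ as a cocycle on $\Gal(\overline k/k)$ with values in the translations of $E$, and let $D$ be the corresponding twist of $E$ \cite[X.2, X.3]{Sil1}.

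Thus $D$ is a smooth projective curve of genus one over $k$. Its geometric points are those of $E$, with the Galois action $\gamma*v=\gamma v+c(\gamma)$, and the same description holds over each $k_b$. The set $V\subset D(\overline k)$ is Galois stable. It defines a reduced subscheme $Z\subset D$ of degree $n^2$.

\begin{lemma}\label{twist}
\leavevmode
\begin{enumerate}
\item[(a)] $Z$ is irreducible.
\item[(b)] For $b\ne\infty$, the pair $(D,Z)$ is isomorphic to $(E,E[n])$ over $k_b$.
\item[(c)] Every closed point of $D_{k_\infty}$ has degree divisible by $n$.
\item[(d)] Over $k'=\C((s))$, where $s^n=u$, the pair $(D,Z)$ is isomorphic to $(E,E[n])$, and all $n^2$ points of $Z$ are rational.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Under the action $*$, the element $\gamma_0^2$ acts on $V$ by $v\mapsto-v$, by Lemma~\ref{additive}. Its conjugate by $\gamma_\infty$ acts by $v\mapsto2w-v$. So the image of $\Gamma$ contains the translation by $2w$. Conjugating by $\gamma_\infty$ again, it contains the translation by $2(w+z)$. As $n$ is odd, it contains all translations. So $\Gamma$ is transitive on $V$.

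(b) It suffices to find a point of $V$ fixed by the local Galois group under $*$, since translation by such a point gives the isomorphism. For $b\notin\{0,1\}$ this group acts trivially on $V$. For $b\in\{0,1\}$, let $\gamma$ be a topological generator. Lemma~\ref{additive} gives $(1-\gamma)(1+\gamma)=2$, respectively $(1-\gamma)(2+\gamma)=3$. So $1-\gamma$ is invertible on $V$, and $(1-\gamma)^{-1}c(\gamma)$ is a fixed point.

(c) For every $v\in D(\overline k_\infty)$ we have $\nu(\gamma_\infty*v)=\nu(v)+1/n$. So the length of every Galois orbit is divisible by $n$.

(d) The absolute Galois group of $k'$ is generated topologically by $\gamma_\infty^n$. The linear action of this element on $V$ is trivial. Since $n$ is odd, also
\[
c(\gamma_\infty^n)=\sum_{j=0}^{n-1}\gamma_\infty^jw=nw+\frac{n(n-1)}2\,z=0 .\qedhere
\]
\end{proof}

\section{The surface and the negative curves}\label{secC}

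Let $X\to\PP^1$ be the relatively minimal smooth projective model of $D$. By Lemmas \ref{additive} and \ref{twist}(b), its fibres over $0$ and $1$ have types $III$ and $IV^*$, and its fibres outside $\{0,1,\infty\}$ are smooth. The next lemma is the reason for twisting.

\begin{lemma}\label{multiple}
The fibre of $X$ over $\infty$ is $nF$, where $F$ is an irreducible rational curve with one node. The closure of $Z$ in $X$ is smooth along $F$, and it meets $F$ transversally in $n$ points.
\end{lemma}

\begin{proof}
Take a component of the fibre, of multiplicity $m$. An arc transversal to it at a general point gives a closed point of $D_{k_\infty}$ of degree $m$. So $n$ divides $m$ by Lemma~\ref{twist}(c). Hence the fibre is $nF$ for some effective divisor $F$.

Let $\widehat X$ be the base change of $X$ to $\C[[u]]$. Let $X'$ be the normalization of its further base change to $\C[[s]]$, where $s^n=u$. Locally on $\widehat X$ we have $u=\varepsilon\varphi^n$, where $\varphi$ is an equation of $F$ and $\varepsilon$ is a unit. So $X'$ is obtained locally by adjoining $s/\varphi$, an $n$-th root of $\varepsilon$. Therefore
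\[
X'\longrightarrow\widehat X
\]
is finite \'etale of degree $n$, and the special fibre $\{s=0\}$ of $X'$ is the pull-back of $F$.

In particular $X'$ is regular, and its canonical class has degree zero on every component of the special fibre. By Lemma~\ref{twist}(d), $X'$ is the minimal regular model of $E_{k'}$. Its special fibre is therefore of type $I_n$, a reduced cycle of $n$ smooth rational curves. This cycle is an \'etale cover of $F$ of degree $n$. So $F$ is reduced, its components are rational, and its only singularity is one node. Since $\PP^1$ is simply connected, each component of $F$ lies under $n$ components of the cycle. So $F$ is irreducible.

The pull-back to $X'$ of the closure of $Z$ is the closure of $E[n]$. By Lemma~\ref{twist}(d) it is a union of $n^2$ sections. These lie in the smooth locus of $X'$, which is the N\'eron model. The kernel of multiplication by $n$ on the N\'eron model is \'etale and separated over $\C[[s]]$, so the sections are pairwise disjoint. Their union is thus regular and transversal to the special fibre. Both properties descend along the \'etale map $X'\to\widehat X$. Finally, the closure of $Z$ has intersection number $n^2$ with the fibre $nF$, so it meets $F$ in $n$ points.
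\end{proof}

\begin{lemma}\label{rational}
The surface $X$ is rational of Picard number $10$, and $K_X\sim-F$.
\end{lemma}

\begin{proof}
Adding the Euler numbers of the singular fibres gives $e(X)=3+8+1=12$, so $\chi(\mathcal O_X)=1$. The only multiple fibre is $nF$. Hence $K_X\sim-nF+(n-1)F=-F$. So all plurigenera vanish, and then $h^1(\mathcal O_X)=0$. By Castelnuovo's criterion $X$ is rational, and $\rho(X)=e(X)-2=10$.
\end{proof}

Let $p\in X$ be the singular point of the fibre of type $III$, and let $\tau$ be the common tangent direction of its two components. Define
\[
\sigma:Y_n\longrightarrow X
\]
to be the blow-up of $p$ followed by the blow-up of $\tau$. Then $Y_n$ is rational of Picard number $12$. In the notation of Lemma~\ref{additive}(a),
\[
K_{Y_n}\sim-\sigma^*F+G'+2G .
\]

\begin{proof}[Proof of the first assertion of Theorem~\ref{main}]
Let $C\subset Y_n$ be the closure of $Z$. It is irreducible by Lemma~\ref{twist}(a). By Lemmas \ref{additive}, \ref{twist}(b) and \ref{multiple}, it is smooth. The map $C\to\PP^1$ has degree $n^2$ and is \'etale outside $\{0,1,\infty\}$. Its ramification points are as follows.
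\[
\begin{array}{c|ccc}
\text{over}&0&1&\infty\\ \hline
\text{number of points}&(n^2-1)/4&(n^2-1)/3&n\\
\text{ramification index}&4&3&n
\end{array}
\]
The Riemann--Hurwitz formula gives
\[
2g(C)-2=-2n^2+\frac34(n^2-1)+\frac23(n^2-1)+n(n-1)=\frac{5n^2-17}{12}-n ,
\]
which is the stated genus. By the same lemmas,
\[
C\cdot\sigma^*F=n,\qquad C\cdot G'=0,\qquad C\cdot G=\frac{n^2-1}4 .
\]
So $K_{Y_n}\cdot C=(n^2-1)/2-n$, and adjunction gives
\[
C^2=\frac{5n^2-17}{12}-\frac{n^2-1}2=-\frac{n^2+11}{12}.
\]

Translation by the point $P$ of Lemma~\ref{point} is a $k$-automorphism of $D$. It extends to an automorphism of $X$ over $\PP^1$. This automorphism fixes $p$ and $\tau$, so it lifts to $Y_n$. Since $P$ has infinite order, the cosets $V+jP$ for $j\in\Z$ are distinct. So $C$ has infinitely many distinct images under automorphisms of $Y_n$.
\end{proof}

\section{Eleven distinct points}

Assume now that $n\ge37$. We must find eleven disjoint $(-1)$-curves on $Y_n$.

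Since $-K_X\sim F$ is nef, adjunction shows that an irreducible curve $R\subset X$ with $R^2\le-2$ is a $(-2)$-curve with $F\cdot R=0$. These curves are exactly the nine components of the two reducible fibres.

By a \emph{plane model} of $X$ we mean a contraction $X\to\PP^2$ of nine disjoint $(-1)$-curves. Their images $p_1,\dots,p_9$ are the \emph{base points} of the model.

\begin{lemma}\label{model}
There is a plane model of $X$ in which every $(-2)$-curve has degree at least $5$.
\end{lemma}

\begin{proof}
The surface $X$ is rational of Picard number $10$ and has no irreducible curve of self-intersection less than $-2$. So it is obtained from $\PP^2$ by nine blow-ups, possibly at infinitely near points. Hence $\Pic X$ has an orthogonal basis $h,e_1,\dots,e_9$ with
\begin{equation}\label{basis}
h^2=1,\qquad e_i^2=-1,\qquad F=3h-e_1-\dots-e_9 .
\end{equation}
The lattice $F^\perp/\Z F$ is the negative definite unimodular lattice $E_8$.

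Omit one component of multiplicity one from each reducible fibre. The remaining seven components span a sublattice $E_6\oplus A_1$. Its discriminant $6$ is squarefree, so it is primitive. By unimodularity, there is $\alpha\in F^\perp$ with $(e_9+\alpha)\cdot R=3$ for each of these seven curves $R$. The map
\[
v\longmapsto v+(v\cdot F)\alpha-\Bigl(v\cdot\alpha+\tfrac12(v\cdot F)\alpha^2\Bigr)F
\]
is an isometry of $\Pic X$ fixing $F$; note that $\alpha^2$ is even. Replace the basis by its image. Then \eqref{basis} still holds, and $e_9\cdot R=3$ for the seven curves.

The multiplicities in a fibre of type $IV^*$ add up to $12$, and $e_9$ has degree $n$ on a fibre. So $e_9$ has degrees $n-33$ and $n-3$ on the two omitted components. Hence $e_9\cdot R\ge3$ for every $(-2)$-curve $R$.

For $\beta\in F^\perp$, the Cauchy--Schwarz inequality gives $(\beta\cdot R)^2\le-2\beta^2$. Applying it to $\beta=e_i-e_9$ and to $\beta=h-3e_9$, we get
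\[
e_i\cdot R\ge3-2=1,\qquad h\cdot R\ge9-4=5 .
\]
In particular, each $e_i$ is positive on every curve contained in a fibre.

We have $(K_X-e_i)\cdot F<0$, so Riemann--Roch shows that $e_i$ is effective. Since $e_i\cdot F=1$, we can write $e_i\sim E_i+W$, where $E_i$ is irreducible with $E_i\cdot F=1$, and $W\ge0$ is contained in fibres. By adjunction $E_i^2\ge-1$. Therefore
\[
-1=e_i^2=E_i^2+E_i\cdot W+e_i\cdot W\ge-1+e_i\cdot W ,
\]
which forces $W=0$. So the $e_i$ are the classes of nine disjoint $(-1)$-curves. Contracting them gives a smooth rational surface of Picard number one, that is, $\PP^2$. By \eqref{basis}, the class of a line is $h$.
\end{proof}

Suppose that no three base points of a plane model are collinear. Then the quadratic transformation centred at any three of them gives another plane model. The old line class is $2h'-e_i'-e_j'-e_l'$ in terms of the new model, so the degree of a $(-2)$-curve drops by a factor of at most $2$. On the other hand, three collinear base points would give a $(-2)$-curve of degree $1$. We conclude:
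\begin{quote}
$(\dagger)$\quad No three base points are collinear in the model of Lemma~\ref{model}, nor in any model obtained from it by at most two such transformations.
\end{quote}

Call a plane model \emph{good} if no three base points are collinear and $p$ lies on none of the nine contracted curves. In a good model we regard $p$ as a point of the plane. We call a base point $p_i$ \emph{free} if the line $pp_i$ contains no other base point. The base points that are not free fall into pairs collinear with $p$. So the number of free points is odd.

\begin{lemma}\label{free}
There is a good plane model with at least three free points.
\end{lemma}

\begin{proof}
Start with the model of Lemma~\ref{model}. Suppose that $p$ lies on the contracted curve over a base point, say $p_1$. Then $p$ is a tangent direction at $p_1$, and the line in this direction contains at most one other base point. Choose base points $p_i,p_j$ off this line. The quadratic transformation centred at $p_1,p_i,p_j$ gives a good model. So we reach a good model $M$ after at most one transformation.

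If $M$ has at least three free points, we are done. Otherwise number the base points so that $p_9$ is free and the pairs are $\{1,2\},\{3,4\},\{5,6\},\{7,8\}$. For $a\in\{3,4\}$, let $M_a$ be obtained from $M$ by the quadratic transformation centred at $p_9,p_1,p_a$. The point $p$ is on no side of this triangle. So $M_a$ is good, by $(\dagger)$. Suppose that $M_3$ and $M_4$ each have only one free point. We derive a contradiction.

The lines $pp_9$, $pp_1$ and $pp_a$ of $M$ become lines through $p$ in $M_a$. They contain one, two and two base points of $M_a$, respectively. These are all the base points other than $p_5,\dots,p_8$. So $p_5,\dots,p_8$ are paired among themselves in $M_a$.

If $\{i,j\}$ is such a pair, then in $M$ the conic through $p_9,p_1,p_a,p_i,p_j$ passes through $p$. This conic is smooth, since no three base points are collinear. So it cannot contain the collinear points $p,p_5,p_6$. The pairing in $M_a$ is therefore $\{5,7\},\{6,8\}$ or $\{5,8\},\{6,7\}$.

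The pairings in $M_3$ and $M_4$ are different. Otherwise two of these conics would share the five points $p,p_9,p_1,p_i,p_j$. They would then coincide and contain the collinear points $p,p_3,p_4$. After interchanging $7$ and $8$ if necessary, we thus have four smooth conics through $p,p_9,p_1$ in $M$, containing respectively the base points with indices
\[
\{3,5,7\},\qquad\{3,6,8\},\qquad\{4,5,8\},\qquad\{4,6,7\}.
\]

Apply to the plane of $M$ the quadratic transformation centred at the non-collinear points $p,p_9,p_1$. It is an isomorphism near $p_3,\dots,p_8$. The four conics become lines. The lines $p_3p_4$, $p_5p_6$, $p_7p_8$ become three distinct concurrent lines, whose common point is none of the six points. Choose coordinates in which these three lines are $x=0$, $y=0$ and $x=y$. The six points are then
\[
(0:1:z_3),\ (0:1:z_4),\ (1:0:z_5),\ (1:0:z_6),\ (1:1:z_7),\ (1:1:z_8).
\]
The four collinearities say that
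\[
z_7=z_3+z_5,\qquad z_8=z_3+z_6,\qquad z_8=z_4+z_5,\qquad z_7=z_4+z_6 .
\]
Comparing the sum of the first two equations with the sum of the last two gives $2z_3=2z_4$. This contradicts $p_3\ne p_4$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Take a model as in Lemma~\ref{free}. Choose two free points $p_i,p_j$ such that neither $pp_i$ nor $pp_j$ has direction $\tau$ at $p$. On $Y_n$, consider
\begin{itemize}
\item the strict transforms of the three lines $pp_i$, $pp_j$ and $p_ip_j$;
\item the seven exceptional curves over the other base points;
\item the curve $G$.
\end{itemize}
Each of the three lines passes through exactly two of the eleven centres of $Y_n\to\PP^2$, and none passes through the centre $\tau$. So these are eleven pairwise disjoint $(-1)$-curves. Contracting them gives a smooth rational surface of Picard number one, that is, $\PP^2$.
\end{proof}

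\section{Consequences}

Put $m_n=(n^2+11)/12$, and let $C\subset Y_n$ be the curve of Section~\ref{secC}. For $n\ge37$, view $Y_n$ as the blow-up of $\PP^2$ at eleven distinct points. Then $C$ is the strict transform of an irreducible plane curve $\overline C$.

\begin{proof}[Proof of Corollary~\ref{corH}]
For $s\ge11$, add $s-11$ points outside $\overline C$. This gives $H(\PP^2;s)\le-m_n/s$, which tends to $-\infty$ with $n$.

For an arbitrary surface $S$ we pull back, as is done in \cite{CD} in positive characteristic. Fix a finite morphism $f:S\to\PP^2$, of degree $\delta$. After a general projective transformation, the eleven points lie outside the branch locus of $f$, and $\overline C$ is not contained in it. Then $f^*\overline C$ is reduced. The blow-up of $S$ at the $11\delta$ preimages of the points is finite of degree $\delta$ over $Y_n$. On it, the strict transform of $f^*\overline C$ is the pull-back of $C$, so it has self-intersection $-\delta m_n$. Adding points outside the curve, we get $H(S;s)=-\infty$ for all $s\ge11\delta$.
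\end{proof}

Some authors blow up only the singular points of the curve. All singular points of $\overline C$ are among the eleven points. So with that convention the ratio for $\overline C$ is at most $(11-m_n)/11$, which also tends to $-\infty$.

\begin{proof}[Proof of Corollary~\ref{corG}]
Let $Y$ be the blow-up of $\PP^2$ at any eleven distinct points, with line class $h$ and exceptional classes $e_i$. Put $N=11h-\sum e_i$. The ideal sheaf of the points is generated by products of eleven linear forms. So $N$ is base point free, and $(h,N)$ embeds $Y$ in a product of two projective spaces. Hence $aN+a'h$ is very ample for all integers $a,a'\ge1$.

Let $L=2N+5h$. Since $K_Y=8h-N$, the classes
\[
2L,\qquad K_Y+L=N+13h,\qquad 2L-K_Y=5N+2h
\]
are very ample. By Kodaira vanishing, the spaces $H^0(Y,2L)$ form a vector bundle over the irreducible variety of ordered $11$-tuples of distinct points. Let $T$ be the open subset of its total space consisting of the sections with smooth zero divisor. The associated double covers $S\to Y$ form a smooth projective family over the irreducible variety $T$. The class $K_S$ is the pull-back of $K_Y+L$, so it is ample.

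Now take $Y=Y_n$ and a general branch curve. It meets $C$ transversally in a nonempty set. So the preimage of $C$ in $S$ is smooth and irreducible, and its self-intersection is $-2m_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corZ}]
We argue as in \cite{BPS}. The fibre component $A$ of Lemma~\ref{additive}(a) satisfies $A\cdot C=1$. Let $M$ be a sufficiently ample divisor. Then $L=A+m_nM$ is ample, and $L\cdot C\equiv1\pmod{m_n}$. Put $\lambda=(L\cdot C)/m_n$. For an integer $j>\lambda$, the Zariski decomposition of $L+jC$ is
\[
L+jC=(L+\lambda C)+(j-\lambda)C ,
\]
because $L+\lambda C$ is nef and orthogonal to $C$. The coefficient $j-\lambda$ has denominator exactly $m_n$.
\end{proof}

\begin{remark}\label{remCD}
Cheng and van Dobben de Bruyn \cite[\S4]{CD} ask the following. Consider a smooth projective family of surfaces over an integral scheme of finite type over $\Z$. Are there finitely many pairs $(a_i,b_i)\in\Q^2$ such that every geometrically integral negative curve, in any fibre of characteristic $\ell>0$, has self-intersection $a_i\ell^e+b_i$ for some $i$ and some $e\ge1$? They note that a positive answer would imply the Bounded Negativity Conjecture.

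The answer is negative for the universal blow-up of $\PP^2_\Z$ at eleven distinct ordered points. Fix $n\ge37$ prime to $6$. Spreading out $(Y_n,C)$ gives, for every large prime $\ell$, an integral curve of self-intersection $-m_n$ in a geometric fibre of characteristic $\ell$. This curve is the only member of its linear system, so it is defined over the residue field of the base. If $a_i\ne0$, then $-m_n=a_i\ell^e+b_i$ holds for at most one prime $\ell$. So $-m_n$ would have to be one of the $b_i$. This cannot hold for all $n$.
\end{remark}

\end{document}
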